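\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem*{theorem}{Theorem 1}
\newtheorem*{theorema}{Theorem A}
\newtheorem*{theoremb}{Theorem B}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Weak backward Lyapunov stability]
{Weak backward Lyapunov stability\\ of all rational maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider backward iteration of small discs under an arbitrary rational map $f$ of the Riemann sphere. In his 2018 ICM address, Przytycki asked whether $f$ must be weakly backward Lyapunov stable, that is, whether the first $n$ pull-backs of a disc of radius $e^{-\delta n}$ centered in the Julia set are always small. This was known when at most one critical orbit lies in or is attracted to the Julia set. We give an affirmative answer for all maps, by showing that every connected set $V$ meeting the Julia set satisfies
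$$\diam V\leq\exp(Cn^{2/3}\log 2n)\,(\diam f^nV)^{1/D},$$
where $D$ is the product of the local degrees of the critical points in the Julia set. The exponent $1/D$ is optimal in general. It follows that the geometric pressure of every rational map can be computed from spanning sets.
\end{abstract}
\maketitle

\section{Introduction}

Much of the geometry and ergodic theory of rational maps rests on iterating small discs backward. Let $f$ be a rational map of degree at least two, with Julia set $J$. We use the spherical metric throughout, and write $B(x,r)$ for the open disc of center $x$ and radius $r$. A \emph{pull-back of order $n$} of a disc $B$ is a connected component of $f^{-n}B$. A basic problem is to bound the size of pull-backs in the presence of recurrent critical points.

The best one can hope for is \emph{backward Lyapunov stability}: a small disc centered in $J$ has small pull-backs of all orders. This holds under various weak forms of hyperbolicity \cite{CJY94,Man93,PRS03}. It also holds for unicritical polynomials with locally connected Julia set and no attracting or neutral cycle in the plane \cite{Lev98}. But it fails already for $z\mapsto z+z^2$, where the interval $[-1/2,0]$ lies in a pull-back of order $n$ of a disc of radius $\mathcal O(1/n)$ centered at $0$. Hence a statement valid for all maps has to restrict the order in terms of the radius. The classical statement of this kind is due to Denker, Przytycki and Urba\'nski.

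\begin{theorem}{\rm (\cite[Lemma 3.4]{DPU96})}
There exist $L\geq1$ and $\gamma>0$ such that, for $x\in J$ and small $r>0$, every pull-back of order $n$ of $B(x,r)$ has diameter at most $L^nr^\gamma$.
\end{theorem}

This gives information only if $r$ decays at a sufficiently fast exponential rate in $n$. In thermodynamic formalism one needs arbitrarily slow rates. Following Przytycki \cite[Definition 3.1]{Prz18a}, we call $f$ \emph{weakly backward Lyapunov stable} if for all $\delta,\varepsilon>0$, all sufficiently large $n$ and all $x\in J$, every pull-back of order at most $n$ of $B(x,e^{-\delta n})$ has diameter at most $\varepsilon$. He proved that for such maps the geometric pressure can be computed from spanning sets, and asked the following \cite[Sect.~6]{Prz18b}:
$$\text{\it Is every rational map weakly backward Lyapunov stable?}$$

The answer was known to be affirmative when at most one critical orbit lies in $J$ or is attracted to $J$ (see \cite[Sect.~6]{Prz18b}). This rests on the work of Levin, Przytycki and Shen \cite{LPS16}, who showed that the lower Lyapunov exponent of the critical value is then nonnegative. With two critical points their conclusion is false, since one critical orbit may come arbitrarily close to the other critical point, or hit it. Our main theorem is an estimate on diameters which allows any number of critical points and any kind of recurrence. Below, ``attracting'' includes superattracting.

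\begin{theorema}
The following holds for every rational map $f$ of degree at least two.
\begin{itemize}
\item[(a)] Let $X$ be a compact set with $fX\subset X$ which contains no attracting periodic point. Let $D$ be the product of the local degrees of $f$ at the critical points in $X$, with $D=1$ if there is none. There exists $C>0$ such that for every connected set $V$ meeting $X$ and every $n\geq1$,
\begin{equation}\label{main}
\diam V\leq\exp(Cn^{2/3}\log 2n)\,(\diam f^nV)^{1/D}.
\end{equation}
\item[(b)] The map $f$ is weakly backward Lyapunov stable. More precisely, let $D$ be as in {\rm (a)} for $X=J$, and let $\alpha>2/3$. For all sufficiently large $n$ and all $x\in J$, every pull-back of order at most $n$ of $B(x,\exp(-n^\alpha))$ has diameter at most $\exp(-n^\alpha/(2D))$.
\end{itemize}
\end{theorema}

In particular, with the exponent fixed at $\gamma=1/D$, the factor $L^n$ in Theorem 1 can be replaced by a subexponential one. As a consequence, spanning sets give the geometric pressure of every rational map (see Theorem B).

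The exponent $1/D$ cannot be improved in general. For $f(z)=1-2/z^2$ the critical points $0$ and $\infty$ both lie in $J$, so $D=4$. Since $f(0)=\infty$, the diameter of $f^2B(0,r)$ is comparable to $r^4$. Also, the example $z+z^2$ shows that the factor in \eqref{main} must grow at least linearly in $n$. We do not know its optimal rate of growth.

The proof shares its use of close returns with an argument of Takahasi \cite{Tak13} in a different setting. To bound the Lyapunov exponents of all invariant measures of certain H\'enon-like maps, he cuts an arbitrary orbit at its \emph{close returns} to the critical set. After a close return the orbit is tied to a critical orbit, which cannot come back early. This forces the return times to double at least, so that the last one outweighs all the earlier ones. A similar doubling appears in our proof, with radii of discs in place of times. No control of the critical orbits is available here, and the doubling comes from the absence of attracting cycles.

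This use of the absence of attracting cycles goes back to Przytycki \cite{Prz93}. It is central in \cite{LPS16}, whose derivative estimates were extended to unicritical skew products by Ji and Shen \cite{JiShe22}. For puzzle pieces, which are nested, it is standard to obtain pull-backs of bounded degree by skipping repeated visits to a critical point. What seems to be new is to make such shortcuts with round discs, and to enlarge the discs between one shortcut and the next.

\section{Strategy and structure of the proof of Theorem A}

We follow the forward images of $V$ by a chain of round discs, each mapped into the next. A close return occurs when a disc contains a critical point. The proof has three steps.
\medskip

\noindent{\it Step 1.} Between two close returns to the same critical point, the radius at least doubles. Hence the part of the chain between them can be deleted, and we may assume that each critical point is met at most once.
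\medskip

\noindent{\it Step 2.} In such a chain, multiplying the last radius by $A>1$ allows us to multiply every radius by at least $A^{1/D}$. If this creates a new close return, we go back to Step 1. We continue until some disc reaches the largest radius at which our local estimates are valid.
\medskip

\noindent{\it Step 3.} If a chain contains a disc of this largest radius, then its last disc cannot be very small. Otherwise, a pigeonhole argument would produce an attracting cycle.
\medskip

We now state the outcome precisely. Fix $X$ as in Theorem A(a). Let $\mathcal C$ be the set of critical points in $X$, and let $\ell_c$ be the local degree at $c\in\mathcal C$. We write $C$ for positive constants which depend only on $f$ and $X$ and may change from line to line. Recall that $f$ has only finitely many attracting cycles. Fix $\rho_0\in(0,1/e)$ so small that:
\begin{itemize}
\item the attracting periodic points and the critical points outside $X$ are at distance more than $4\rho_0$ from $X$;
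\item the closures of the discs $B(c,4\rho_0)$, $c\in\mathcal C$, are pairwise disjoint, and on a neighborhood of each of them $f$ has the form $\zeta\mapsto\zeta^{\ell_c}$ in suitable conformal charts at the source and the target.
\end{itemize}
The next lemma is the only dynamical property of $X$ that we use, apart from its invariance.

\begin{lemma}\label{nc}
If $w\in X$, $0<r\leq4\rho_0$ and $k\geq1$, then $f^kB(w,r)$ is not contained in $B(w,r/2)$.
\end{lemma}

\begin{proof}
Otherwise, by the Schwarz Lemma, $f^k$ has an attracting fixed point in $B(w,r)$. This contradicts the choice of $\rho_0$.
\end{proof}

Set $s_0=2+\log(1/\rho_0)$, and let $s\geq s_0$ be a parameter. For $w\in X$ define
$$\rho(w)=\min\{\rho_0,\dist(w,\mathcal C)\},\qquad T(w)=\min\{s,\log(1/\rho(w))\}.$$
We put $\rho(w)=\rho_0$ if $\mathcal C$ is empty. Note that $1\leq T(w)\leq s$. Steps 1--3 lead to the following estimate.

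\begin{prop}\label{key}
There exists $C>0$ such that for all $s\geq s_0$ and $n\geq1$, every connected set $V$ and every $w\in V\cap X$,
$$\diam V\leq\exp\Big(Cs^2\log s+\frac Cs\sum_{j=0}^{n-1}T(f^jw)\Big)(\diam f^nV)^{1/D}.$$
\end{prop}

To deduce Theorem A we need to bound the sum. The argument is that of \cite[Lemma 1]{Prz93} (see also \cite[Lemma 2.3]{DPU96}), and we include it for completeness.

\begin{lemma}\label{sum}
For all $w\in X$, $s\geq s_0$ and $n\geq1$,
$$\sum_{j=0}^{n-1}T(f^jw)\leq C(n\log s+s).$$
\end{lemma}

\begin{proof}
Let $u\geq\log(1/\rho_0)$ and $r=e^{-u}$. Suppose that $f^iw$ and $f^{i+k}w$ both lie in $B(c,r)$, where $c\in\mathcal C$ and $k\geq1$. Put $L=\max\{2,\sup|f'|\}$. Since $|f'|\leq Cr$ on $B(c,4r)$, the set $f^kB(c,4r)$ has diameter at most $CL^kr^2$. This set meets $B(c,r)$, and by Lemma \ref{nc} it is not contained in $B(c,2r)$. Hence $CL^kr^2>r$. Together with $k\geq1$, this gives $k\geq u/C$.

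Therefore the number of $j\in[0,n)$ with $T(f^jw)>u$ is at most $C(1+n/u)$. This number is zero for $u\geq s$. Integrating in $u$ we obtain
$$\sum_{j=0}^{n-1}T(f^jw)\leq n\log\frac1{\rho_0}+C\int_1^s\Big(1+\frac nu\Big)du\leq C(n\log s+s).\qedhere$$
\end{proof}

Take $s=s_0+n^{1/3}$. By Lemma \ref{sum}, the argument of the exponential in Proposition \ref{key} is at most
$$C\Big(s^2\log s+\frac{n\log s}{s}+1\Big)\leq Cn^{2/3}\log2n.$$
This gives Theorem A(a).

For Theorem A(b), take $X=J$. Let $V$ be a pull-back of order $j\leq n$ of $B(x,\exp(-n^\alpha))$, where $x\in J$. Since $f^j$ maps $V$ onto this disc, $V$ contains a preimage of $x$, and so meets $J$. By \eqref{main}, and trivially if $j=0$,
$$\diam V\leq\exp(Cn^{2/3}\log2n)\,\big(2\exp(-n^\alpha)\big)^{1/D}\leq\exp(-n^\alpha/(2D))$$
for all large $n$. For any $\delta>0$ we have $e^{-\delta n}\leq\exp(-n^{3/4})$ for large $n$. Hence the case $\alpha=3/4$ yields weak backward Lyapunov stability.
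\medskip

It remains to prove Proposition \ref{key}, which is done in Sect.~3. In Sect.~4 we give applications to the geometric pressure (Theorem B) and to derivatives along critical orbits.

\section{Proof of Theorem A}
Throughout this section $s\geq s_0$ is fixed, and no constant depends on it. In Sect.~\ref{local} and Sect.~\ref{chains} we set up the chains of discs. Steps 1, 2 and 3 are carried out in Sect.~\ref{close}, Sect.~\ref{inflate} and Sect.~\ref{full} respectively.

\subsection{Local estimates}\label{local}
Let $w\in X$. If $\rho(w)<\rho_0$, let $c(w)$ be the point of $\mathcal C$ nearest to $w$, and put $\ell(w)=\ell_{c(w)}$. Otherwise put $\ell(w)=1$.

\begin{lemma}\label{loc}
There exists $C_0\geq10$ such that the following holds for all $w\in X$, with $\rho=\rho(w)$ and $\ell=\ell(w)$.
\begin{itemize}
\item[(a)] We have $|f'(w)|\geq\rho^{\ell-1}/C_0$. If $0<\dist(y,w)\leq\rho/C_0$, then
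$$\left|\log\frac{\dist(fy,fw)}{|f'(w)|\dist(y,w)}\right|\leq C_0\frac{\dist(y,w)}{\rho}.$$
\item[(b)] If $\rho<\rho_0$ and $0<r\leq\rho_0$, then
$$fB(w,r)\subset B\big(fw,\,C_0r\max\{r,\rho\}^{\ell-1}\big).$$
\item[(c)] Let $\rho<\rho_0$ and $0<r\leq\rho_0$. If a connected set $W$ contains $w$ and a point at distance at least $r$ from $w$, then some $y\in W$ satisfies
$$\dist(fy,fw)\geq C_0^{-1}r\max\{r,\rho\}^{\ell-1}.$$
\end{itemize}
\end{lemma}

\begin{proof}
If $\rho=\rho_0$, then $w$ is at distance at least $\rho_0$ from all critical points, and (a) follows from Taylor's formula and compactness.

Suppose $\rho<\rho_0$. We use the charts at $c(w)$ and at its image. They are bi-Lipschitz, and their derivatives vary by a factor $1+\mathcal O(d)$ over a distance $d$. Let $\zeta_0$ be the coordinate of $w$, so that $|\zeta_0|$ is comparable to $\rho$. We have
\begin{equation}\label{factor}
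|\zeta^\ell-\zeta_0^\ell|=\prod_{\omega^\ell=1}|\zeta-\omega\zeta_0|.
\end{equation}
The number $d_\omega=|\omega\zeta_0-\zeta_0|$ vanishes for $\omega=1$, and is comparable to $\rho$ for $\omega\neq1$. If $|\zeta-\zeta_0|$ is small compared with $\rho$, then each factor with $\omega\neq1$ equals $d_\omega(1+\mathcal O(|\zeta-\zeta_0|/\rho))$. This gives (a). Bounding each factor by $|\zeta-\zeta_0|+d_\omega$ gives (b).

For (c), choose a constant $M\geq1$ such that the closed coordinate disc $\{|\zeta-\zeta_0|\leq r/M\}$ lies in $B(w,r)$. Being connected, $W$ meets each circle $\{|\zeta-\zeta_0|=u\}$ with $0<u\leq r/M$. Choose $u\in[r/(2M),r/M]$ at distance at least $r/(5\ell M)$ from each of the $\ell$ numbers $d_\omega$. On the corresponding circle,
$$|\zeta-\omega\zeta_0|\geq|u-d_\omega|\geq C^{-1}\max\{r,d_\omega\}$$
for every $\omega$. Now (c) follows from \eqref{factor}.
\end{proof}

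\subsection{Chains of discs}\label{chains}
We call $w\in X$ \emph{deep} if $\rho(w)\leq e^{-s}$, and \emph{shallow} otherwise. Thus $T(w)=s$ if $w$ is deep, and $\rho(w)=e^{-T(w)}$ if $w$ is shallow. The largest radius that we allow at $w$ is
$$\kappa(w)=\frac{T(w)e^{-T(w)}}{C_0s}.$$
Observe that
\begin{equation}\label{kappa}
\frac{e^{-s}}{C_0s}\leq\kappa(w)\leq\min\Big\{\frac1{C_0s},\ \frac{e^{-T(w)}}{C_0}\Big\}\leq\frac{\rho_0}{10}.
\end{equation}
Set $K=9^{\deg f}C_0$. For $r>0$ define
$$\varphi_w(r)=\begin{cases}e^{T(w)/s}\,|f'(w)|\,r&\text{if $w$ is shallow,}\\[2pt]
K\,r\max\{r,\rho(w)\}^{\ell(w)-1}&\text{if $w$ is deep.}\end{cases}$$
This is a slight overestimate of the radius of the image of $B(w,r)$, by a function which is piecewise a power of $r$. Clearly,
\begin{equation}\label{scale}
\varphi_w(\lambda r)\leq\lambda\varphi_w(r)\quad\text{for }0<\lambda\leq1.
\end{equation}

\begin{lemma}\label{model}
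There exists $C_1>0$ such that the following holds for all $w\in X$ and $0<r\leq\kappa(w)$.
\begin{itemize}
\item[(a)] $fB(w,r)\subset B(fw,\varphi_w(r))$.
\item[(b)] If a connected set $W$ contains $w$ and a point at distance at least $r$ from $w$, then some $y\in W$ satisfies
$$\dist(fy,fw)\geq e^{-C_1T(w)/s}\varphi_w(r).$$
\item[(c)] $\varphi_w(\kappa(w))\geq e^{-C_1T(w)}\kappa(w')$ for every $w'\in X$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $\ell=\ell(w)$, and suppose first that $w$ is shallow. Then $C_0r/\rho(w)\leq T(w)/s\leq1$. So Lemma \ref{loc}(a) gives (a). Applied to a point of $W$ at distance exactly $r$ from $w$, it gives (b) for $C_1\geq2$. Moreover,
$$\varphi_w(\kappa(w))\geq\frac{e^{-(\ell-1)T(w)}}{C_0}\cdot\frac{e^{-T(w)}}{C_0s}\geq\frac{e^{-\ell T(w)}}{C_0}\,\kappa(w')$$
by \eqref{kappa}. Since $T(w)\geq1$, this gives (c) for large $C_1$.

Suppose next that $w$ is deep, so that $T(w)=s$. Lemma \ref{loc}(b) gives (a), and Lemma \ref{loc}(c) gives (b) for $C_1\geq\log(C_0K)$. Finally, (c) follows from $\varphi_w(\kappa(w))\geq(e^{-s}/C_0)^{\ell}$ and $\kappa(w')\leq1$.
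\end{proof}

A \emph{chain} is a finite sequence of discs $B_j=B(w_j,r_j)$, $0\leq j\leq m$, such that $w_j\in X$ and $0<r_j\leq\kappa(w_j)$ for all $j$, and
\begin{equation}\label{chain}
\dist(fw_j,w_{j+1})+\varphi_{w_j}(r_j)\leq r_{j+1}\quad\text{for }0\leq j<m.
\end{equation}
We allow $m=0$, and the centers need not form an orbit. By Lemma \ref{model}(a), we have $fB_j\subset B_{j+1}$ for $j<m$. The disc $B_j$ is called \emph{full} if $r_j=\kappa(w_j)$.

\subsection{Close returns}\label{close}
An index $j<m$ of a chain is a \emph{close return to $c\in\mathcal C$} if $w_j$ is deep, $c(w_j)=c$ and $\rho(w_j)\leq r_j$. In this case $\varphi_{w_j}(r_j)=Kr_j^{\ell_c}$.

\begin{lemma}\label{double}
Let $k<k'$ be close returns of a chain to the same critical point. Then:
\begin{itemize}
\item[(a)] $r_{k'}\geq2r_k$;
\item[(b)] the sequence obtained by deleting $B_{k+1},\ldots,B_{k'}$ is a chain, with the same first and last discs.
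\end{itemize}
\end{lemma}

\begin{proof}
Let $c$ be the critical point and $\ell=\ell_c$. We have $B(c,8r_k)\subset B(w_k,9r_k)$, and $9r_k\leq\rho_0$ by \eqref{kappa}. Lemma \ref{loc}(b), the choice of $K$ and \eqref{chain} give
$$fB(c,8r_k)\subset B\big(fw_k,C_0(9r_k)^\ell\big)\subset B(fw_k,Kr_k^\ell)\subset B_{k+1}.$$
Hence
$$f^{k'-k}B(c,8r_k)\subset B_{k'}\subset B(c,2r_{k'}).$$
By Lemma \ref{nc} we have $2r_{k'}>4r_k$, which proves (a).

It follows that $\dist(w_k,w_{k'})\leq r_k+r_{k'}<2r_{k'}$. Using Lemma \ref{loc}(b) at $w_{k'}$, and then (a), we get
$$\dist(fw_k,fw_{k'})\leq C_0(2r_{k'})^\ell\leq\tfrac12Kr_{k'}^\ell,\qquad
\varphi_{w_k}(r_k)=Kr_k^\ell\leq\tfrac14Kr_{k'}^\ell.$$
Therefore
$$\dist(fw_k,w_{k'+1})+\varphi_{w_k}(r_k)\leq\dist(fw_{k'},w_{k'+1})+\varphi_{w_{k'}}(r_{k'})\leq r_{k'+1}.$$
This is \eqref{chain} for the new pair of consecutive discs. Since $0\leq k$ and $k'<m$, the first and last discs are kept.
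\end{proof}

\subsection{Enlarging a chain}\label{inflate}
We now enlarge the discs, applying Lemma \ref{double} whenever a critical point is met twice.

\begin{lemma}\label{enlarge}
Every chain can be turned into a chain containing a full disc, by deleting some discs other than the first and the last, and enlarging the remaining discs about their centers. This can be done so that, if the last radius is multiplied by $A\geq1$, then every remaining radius is multiplied by at least $A^{1/D}$.
\end{lemma}

\begin{proof}
As long as there is no full disc, we repeat the following operation.

First apply Lemma \ref{double}(b) until there is at most one close return to each critical point, and relabel the discs as $B_0,\ldots,B_m$. Put $\beta_m=1$, and for $j<m$ put
$$\beta_j=\begin{cases}\beta_{j+1}/\ell(w_j)&\text{if $j$ is a close return,}\\ \beta_{j+1}&\text{otherwise.}\end{cases}$$
Since each critical point contributes at most once, $\beta_j\geq1/D$ for every $j$.

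Next, let $\lambda>1$ be the largest number such that:
\begin{itemize}
\item $\lambda^{\beta_j}r_j\leq\kappa(w_j)$ for every $j$;
\item $\lambda^{\beta_j}r_j\leq\rho(w_j)$ whenever $j<m$, $w_j$ is deep, and $j$ is not a close return.
\end{itemize}
It exists because all these inequalities are strict for $\lambda=1$. On the interval $[r_j,\lambda^{\beta_j}r_j]$, the function $\varphi_{w_j}$ is a multiple of $r^{\ell(w_j)}$ if $j$ is a close return, and is linear otherwise. In both cases,
$$\varphi_{w_j}(\lambda^{\beta_j}r_j)=\lambda^{\beta_{j+1}}\varphi_{w_j}(r_j)\quad\text{for }j<m.$$
Multiplying \eqref{chain} by $\lambda^{\beta_{j+1}}\geq1$, we see that the discs $B(w_j,\lambda^{\beta_j}r_j)$ form a chain. We replace the old chain by this one, which completes the operation.

By the maximality of $\lambda$, either the new chain contains a full disc, or an index has become a close return. A close return remains one unless it is deleted. So the number of indices which are not close returns decreases with each operation that produces no full disc, and the process stops. Each operation multiplies the last radius by $\lambda$ and every remaining radius by at least $\lambda^{1/D}$. Taking products gives the last assertion.
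\end{proof}

\subsection{Chains containing a full disc}\label{full}
The bound in the next lemma does not depend on the length of the chain.

\begin{lemma}\label{bottom}
There exists $C_2>0$ such that, if a chain contains a full disc, then its last radius is at least $\exp(-C_2s^2\log s)$.
\end{lemma}

\begin{proof}
Let $\mathcal B^0$ be the given chain, and let $r$ be its last radius. We define chains $\mathcal B^i$ inductively, each containing a full disc. Let $F_i=B(x_i,\kappa(x_i))$ be the last full disc of $\mathcal B^i$. If $F_i$ is the last disc of $\mathcal B^i$, we stop and put $q=i$. Otherwise, the discs after $F_i$ form a chain, and we apply Lemma \ref{enlarge} to it to obtain $\mathcal B^{i+1}$. The number of discs decreases at each step, so $q$ is finite.

Write the last radius of $\mathcal B^i$ as $re^{a_i}$. Then $0=a_0\leq a_1\leq\cdots\leq a_q$. Since the last disc of $\mathcal B^q$ is full, \eqref{kappa} gives
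\begin{equation}\label{aq}
re^{a_q}\geq\frac{e^{-s}}{C_0s}.
\end{equation}
So it suffices to show that $a_q\leq Cs^2\log s$.

We first bound the increments. Let $i<q$, and let $B(w',r')$ be the disc following $F_i$ in $\mathcal B^i$. By \eqref{chain} and Lemma \ref{model}(c), we have $r'\geq e^{-C_1T(x_i)}\kappa(w')$. This disc is not deleted in the passage to $\mathcal B^{i+1}$, because it is the first disc of the chain to which Lemma \ref{enlarge} is applied. Its radius is multiplied by at least $e^{(a_{i+1}-a_i)/D}$, and remains at most $\kappa(w')$. Hence
\begin{equation}\label{gap}
a_{i+1}-a_i\leq DC_1T(x_i).
\end{equation}

Next we divide $X$ into small pieces. For an integer $p\in[1,s]$, put
$$X_p=\{w\in X\colon p\leq T(w)<p+1\},\qquad\kappa_p=\frac{pe^{-p-1}}{C_0s}.$$
On $X_p$ we have $\kappa_p\leq\kappa\leq6\kappa_p$. The set $X_p$ is covered by at most $C$ closed discs of radius $e^{-p}$. Indeed, for $p>\log(1/\rho_0)$ we take the discs centered in $\mathcal C$, and for the other values of $p$ we cover the whole sphere. Since $e^{-p}/\kappa_p=eC_0s/p$, we can partition $X_p$ into at most $C(s/p)^2$ sets of diameter at most $\kappa_p/4$. We call them \emph{cells of level $p$}.

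We claim that
\begin{equation}\label{window}
a_{i'}-a_i\leq D\log24\quad\text{if $i<i'$ and $x_i$, $x_{i'}$ lie in the same cell.}
\end{equation}
Let $p$ be the level of the cell. The disc $F_{i'}$ arises by enlargement from a disc $B(x_{i'},r'')$ which comes after $F_i$ in $\mathcal B^i$. By Lemma \ref{enlarge},
$$r''\leq\kappa(x_{i'})\,e^{-(a_{i'}-a_i)/D}.$$
If the claim fails, then $r''\leq\kappa_p/4$. Since $\mathcal B^i$ is a chain, for some $k\geq1$ we then have
$$f^kF_i\subset B(x_{i'},r'')\subset B(x_i,\kappa_p/2)\subset B(x_i,\kappa(x_i)/2).$$
This contradicts Lemma \ref{nc}, and the claim holds.

The intervals $[a_i,a_{i+1}]$, $0\leq i<q$, cover $[0,a_q]$ if $q\geq1$. By \eqref{gap} and \eqref{window}, those for which $x_i$ lies in a given cell of level $p$ are all contained in one interval of length $D\log24+DC_1(p+1)\leq Cp$. Summing over the cells we obtain
$$a_q\leq\sum_{1\leq p\leq s}C\Big(\frac sp\Big)^2p\leq Cs^2\log s.\qedhere$$
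\end{proof}

\subsection{Proof of Proposition \ref{key}}
We first combine the last two lemmas.

\begin{lemma}\label{holder}
The first and last radii of any chain satisfy
$$r_0\leq\exp(C_2s^2\log s)\,r_m^{1/D}.$$
\end{lemma}

\begin{proof}
Apply Lemma \ref{enlarge}, and let $A$ be the factor by which the last radius is multiplied. The first disc is kept and its new radius is less than $1$, so $r_0A^{1/D}\leq1$. The new chain contains a full disc, so $r_mA\geq\exp(-C_2s^2\log s)$ by Lemma \ref{bottom}. Eliminating $A$ gives the result.
\end{proof}

Now let $V$, $w$ and $n$ be as in Proposition \ref{key}. We may assume that $V$ is compact and is not a point. For $0\leq j\leq n$ put
$$w_j=f^jw,\qquad v_j=\max_{y\in V}\dist(f^jy,w_j),\qquad u_j=\min\{v_j,\kappa(w_j)\},$$
and put $e_j=C_1T(w_j)/s$. All $v_j$ are positive. Lemma \ref{model}(b), applied to $W=f^jV$, gives
\begin{equation}\label{lower}
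\varphi_{w_j}(u_j)\leq e^{e_j}v_{j+1}\quad\text{for }0\leq j<n.
\end{equation}

Let $k$ be the largest $j\in[0,n]$ with $v_j\geq\kappa(w_j)$, and let $k=0$ if there is no such $j$. Then $u_j=v_j$ for $k<j\leq n$. Define
$$r_j=u_j\exp\Big(-\sum_{i=j}^{n-1}e_i\Big)\quad\text{for }k\leq j\leq n.$$
Clearly $r_j\leq\kappa(w_j)$. For $k\leq j<n$, \eqref{scale} and \eqref{lower} give
$$\varphi_{w_j}(r_j)\leq\exp\Big(-\sum_{i=j}^{n-1}e_i\Big)\varphi_{w_j}(u_j)\leq\exp\Big(-\sum_{i=j+1}^{n-1}e_i\Big)v_{j+1}=r_{j+1}.$$
Since $fw_j=w_{j+1}$, the discs $B(w_j,r_j)$, $k\leq j\leq n$, form a chain. Its last radius satisfies $r_n\leq v_n\leq\diam f^nV$. By Lemma \ref{holder},
$$u_k\leq\exp\Big(C_2s^2\log s+\sum_{i=0}^{n-1}e_i\Big)(\diam f^nV)^{1/D}.$$

Finally, either $u_k=v_0$, or $u_k=\kappa(w_k)\geq e^{-s}/(C_0s)$. Since $\diam V\leq2v_0$ and the sphere has finite diameter, in both cases $\diam V\leq Cse^su_k$. The factor $Cse^s$ is absorbed in $\exp(Cs^2\log s)$. This proves Proposition \ref{key}, and with it Theorem A. \qed

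\section{Geometric pressure and derivatives along critical orbits}
We end with two applications. Let $t>0$. For $z$ in the sphere, the \emph{tree pressure} at $z$ is
$$\limsup_{n\to\infty}\frac1n\log\sum_{y\in f^{-n}(z)}|(f^n)'(y)|^{-t}.$$
It takes the same value $P_{\rm tree}(t)$ for all $z$ outside a set of Hausdorff dimension zero, and this value agrees with the variational and hyperbolic definitions of the geometric pressure \cite{PRS04}.

A set $Y\subset J$ is \emph{$(n,\varepsilon)$-spanning} if for each $x\in J$ there exists $y\in Y$ such that $\dist(f^jx,f^jy)\leq\varepsilon$ for $0\leq j<n$. The \emph{spanning pressure} is
$$P_{\rm span}(t)=\lim_{\varepsilon\to0}\limsup_{n\to\infty}\frac1n\log\inf_Y\sum_{y\in Y}|(f^n)'(y)|^{-t},$$
where the infimum is over all $(n,\varepsilon)$-spanning sets. For continuous potentials this is one of the usual definitions of pressure. The potential $-t\log|f'|$, however, is unbounded when $J$ contains a critical point.

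\begin{theoremb}
For every rational map of degree at least two and every $t>0$,
$$P_{\rm span}(t)=P_{\rm tree}(t).$$
\end{theoremb}

\begin{proof}
By \cite[Theorem 3.2]{Prz18a}, the inequality $P_{\rm span}(t)\geq P_{\rm tree}(t)$ holds for every rational map of degree at least two and every $t>0$, and equality holds if the map is weakly backward Lyapunov stable. By Theorem A(b), this condition is always satisfied.
\end{proof}

The second application uses the exact value of the exponent in \eqref{main}, and the freedom in the choice of $X$.

\begin{cor}\label{critical}
Let $c$ be a critical point of $f$ which is not in the basin of an attracting cycle. Suppose that the closure of its forward orbit contains no other critical point. Then there exists $C>0$ such that for every $n\geq1$,
$$|(f^n)'(fc)|\geq\exp(-Cn^{2/3}\log2n).$$
\end{cor}

\begin{proof}
Let $X$ be the closure of $\{f^jc\colon j\geq0\}$. It satisfies the assumptions of Theorem A(a), with $D=\ell_c$. For fixed $n$, as $r\to0$ we have
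$$\diam f^{n+1}B(c,r)\leq\big(C|(f^n)'(fc)|+o(1)\big)r^{\ell_c},$$
where $C$ is independent of $n$. Apply \eqref{main} to $V=B(c,r)$ and the iterate $f^{n+1}$. Dividing by $r$ and letting $r\to0$ gives the result.
\end{proof}

\noindent{\it Remark.} For $z\mapsto z^d+a$, Corollary \ref{critical} contains the theorem of Levin, Przytycki and Shen \cite{LPS16} that the lower Lyapunov exponent of the critical value is nonnegative unless it is attracted to an attracting cycle. Thus \eqref{main} may be viewed as a form of their theorem which remains true when critical orbits interact.

\end{document}
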